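\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{NaC}{Notation and Convention}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\pr}[1]{\langle #1\rangle}

\title[Sharp BG inequalities on CY double/triple solids]
{Sharp Bogomolov--Gieseker inequalities on Calabi--Yau double/triple solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
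Let $X$ be any smooth Calabi--Yau double or triple solid. We bound the second Chern character of slope semistable sheaves on $X$. The bound is attained on infinitely many intervals of slopes, including an interval around $1/2$, and it is asymptotically optimal as the slope tends to zero.

We also prove the Bayer--Macr\`i--Toda conjecture for $X$ in its original form, with no correction term and for all values of the parameters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and Results}
Let $X\subset\bP(1,1,1,1,w-4)$ be a smooth hypersurface of degree $w\in\{8,6\}$ which misses the singular point, and let $H$ be the class of $\mcO_X(1)$. Then $X$ is a Calabi--Yau threefold and a cover of $\bP^3$ of degree $m:=H^3$, with $m=2$ for $w=8$ and $m=3$ for $w=6$. We call it a \emph{double} or \emph{triple cover CY3}.

Extending Li's work on the quintic \cite{li19}, Koseki \cite{kos} improved the classical Bogomolov--Gieseker (BG) inequality on a general such $X$. He deduced the inequality conjectured by Bayer, Macr\`i and Toda \cite{bmt,bms}, but with a correction term $\Gamma=\frac13H^2$ or $\frac29H^2$ and on a part of the parameter space. He expected that one can take $\Gamma=0$.

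Stability conditions are now known to exist on all smooth projective varieties \cite{li26}. The inequality with some correction term has been proved for many Calabi--Yau threefolds \cite{fklr}, and then in general \cite{llpz}; see also \cite{cf,rek}. Gepner type stability conditions have been constructed on hypersurfaces and double covers \cite{oai,alt}, and Xu \cite{xu} has improved Li's bound on the quintic. To our knowledge, these works neither improve Koseki's bound for $\ch_2$ on $X$ nor remove $\Gamma$. We do both.

To state the bound, put
\[
h(s):=\tfrac m6(s^3-s)+4s,\qquad h_k:=h(k)=\chi(\mcO_X(k)),
\]
and for $k\ge1$ consider the points
\[
A_k:=\frac{(k,-k^2/2)}{h_k-1},\quad
B_k:=\frac{(k,-k^2/2)}{h_k-2},\quad
C_k:=\frac{(2k+1,\ 1/2-k-k^2)}{3h_k-h_{k-1}-3}.
\]
Let $a_k,b_k$ be the first coordinates of $A_k,B_k$, so that $\frac12=b_1>a_1>b_2>a_2>\cdots\to0$. Let $\ell_k$ (resp.\ $\lambda_k$) be the affine function whose graph contains $A_k,A_{k+1}$ (resp.\ $C_k,B_{k+1}$). Define
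\[
\Xi(x):=\begin{cases}
-kx/2 & (x\in[a_k,b_k],\ k\ge1)\\
\lambda_1(x) & (x\in[b_2,a_1])\\
\max\{\ell_{k-1}(x),\min\{\ell_{k+1}(x),\lambda_k(x)\}\} & (x\in[b_{k+1},a_k],\ k\ge2),
\end{cases}
\]
and extend it to $[0,1]$ by $\Xi(0)=0$ and $\Xi(1-x)=\Xi(x)-x+\frac12$. For $m=2$ and $m=3$ respectively, the four pieces to the left of $1/2$ are
\[
\begin{cases}
x/2-1/3 & (x\in[1/6,2/9])\\ -x & (x\in[2/9,1/4])\\
x-1/2 & (x\in[1/4,1/3])\\ -x/2 & (x\in[1/3,1/2]),
\end{cases}\qquad
\begin{cases}
(x-1)/4 & (x\in[19/117,1/5])\\ -x & (x\in[1/5,2/9])\\
x/2-1/3 & (x\in[2/9,1/3])\\ -x/2 & (x\in[1/3,1/2]).
\end{cases}
\]

\begin{thm}\label{thm:main}
Let $X$ be a double or triple cover CY3, and let $E$ be a torsion free slope semistable sheaf with $\mu(E):=H^2\ch_1(E)/H^3\ch_0(E)\in[-1,1]$. Then
\begin{equation}\label{eq:main}
\xi(E):=\frac{H\ch_2(E)}{H^3\ch_0(E)}\le\Xi(|\mu(E)|).
\end{equation}
\end{thm}

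This is strictly stronger than \cite[Theorem 1.1]{kos} whenever $0<|\mu|<1$. At $\mu=1/2$ the bound drops from $0$ to $-1/4$. Near $\mu=0$ its order changes from $-|\mu|$ to $-|\mu|^{1/2}$. Both improvements are optimal. Put
\[
\theta(N):=\frac{N+\sqrt{N^2-4}}2,\qquad
p_{i,j}:=\frac{\theta(4)\,i-j}{\theta(4)(h_i-1)-(h_j-1)}.
\]

\begin{thm}\label{thm:sharp}
Let $x$ be a rational number satisfying one of the following:
\begin{enumerate}
\item $x=a_k$ or $x\in[k/(\theta(h_k)-1),\,b_k]$, for some $k\ge1$;
\item $x\in[p_{k+1,k+2},\,p_{k,k-1}]$, for some $k\ge2$;
\item $m=2$ and $x\in[\frac16,\frac{3-\sqrt3}6]\cup[\frac14,1-\frac1{\sqrt2}]$.
\end{enumerate}
Then there are slope stable sheaves of slopes $x$ and $1-x$ for which \eqref{eq:main} is an equality.

Moreover, for an arbitrary rational $x$ let $\Phi(x)$ be the supremum of $\xi(E)$ over the slope semistable sheaves of slope $x$. As $x\to0^+$, both $\Phi(x)$ and $\Xi(x)$ equal $-\sqrt{3x/(2m)}+O(x^{3/4})$.
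\end{thm}

The case $k=1$ of (1) gives every rational slope in $[\frac{\sqrt3-1}2,\frac{3-\sqrt3}2]$. For $m=2$, the listed intervals and their reflections cover more than half of $[0,1]$.

On the way we prove the full conjecture of \cite{bmt,bms} for $X$.

\begin{thm}\label{thm:bmt}
Let $X$ be a double or triple cover CY3. For all real numbers $\alpha,\beta$ with $\alpha>\beta^2/2$, every $\nu_{\beta,\alpha}$-semistable object $E$ satisfies
\[
Q_{\alpha,\beta}(E):=(2\alpha-\beta^2)\overline\Delta_H(E)+4(H\ch_2^\beta(E))^2-6H^2\ch_1^\beta(E)\ch_3^\beta(E)\ge0,
\]
where $\overline\Delta_H=(H^2\ch_1)^2-2H^3\ch_0H\ch_2$.
\end{thm}

This enlarges the family of stability conditions in \cite[Theorem 1.3]{kos} to the whole family predicted in \cite{bms}; see Theorem \ref{thm:stab}.

\subsection{Strategy of the proof}
The proofs in \cite{li19,kos} restrict sheaves to curves. We stay on $X$ and use the autoequivalence $G$ which tensors with $\mcO_X(1)$ and then applies the spherical twist at $\mcO_X$. It satisfies $G^w\cong[2]$.
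\begin{enumerate}
\item Each chord of the parabola $\alpha=\beta^2/2$ defines a t-structure. For suitable chords, $G$ moves this t-structure forward, and $G^2$ moves it by at most one shift. This gives linear inequalities for Chern characters.
\item These inequalities prove Theorem \ref{thm:bmt} on short chords. A subdivision argument extends it to all chords.
\item Truncating along chords with integral end points, we bound the number of sections of Brill--Noether semistable objects on $X$. Theorem \ref{thm:main} follows by wall-crossing.
\item Extremal sheaves are built from Kronecker modules.
\end{enumerate}

Toda \cite{tod} proposed that $G$ should be related to a stronger BG inequality. The argument of Lemma \ref{lem:G}, and the use of periodicity and positivity to compare translates of a t-structure, appear for the quintic in \cite{oai}. That paper takes Xu's inequality as an input, whereas we start from the classical one. Indexing t-structures by roots of polynomials, and ordering them, follows Li \cite{li25}. Brill--Noether stability, universal extensions and the wall-crossing in (3) are used as in \cite{li19,kos}. Step (4) follows Dr\'ezet's use of Kronecker modules on $\bP^2$ \cite{dre}.

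\subsection{Open problems}
\begin{enumerate}
\item We have not determined the optimal function $\Phi$ at all slopes. We do not expect it to equal $\Xi$ everywhere. Rather, we expect a square root singularity at each $a_k$, like the one at $0$.
\item It would be interesting to carry out the same program for hypersurfaces of degree $10$ in $\bP(1,1,1,2,5)$.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{sec:pre} introduces the t-structures, and Section \ref{sec:G} studies the action of $G$ on them. Theorem \ref{thm:bmt} is proved in Section \ref{sec:bmt}, and the resulting stability conditions are used in Section \ref{sec:stab}. Section \ref{sec:cliff} contains the bound on sections. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:main} and \ref{sec:sharp}.

\begin{NaC}
The ground field is $\bC$. We write $\mcO=\mcO_X$ and $\ch^\beta=e^{-\beta H}\ch$.
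\begin{itemize}
\item $v(E)=(r,c,d,e):=\frac1m(H^3\ch_0,H^2\ch_1,H\ch_2,\ch_3)(E)$.
\item For a real polynomial $P=u_0+u_1s+u_2s^2+u_3s^3$ we put
\[
\pr{P,E}:=u_0r+u_1c+2u_2d+6u_3e.
\]
Thus $\pr{P,\mcO(k)}=P(k)$, $\pr{P,E(1)}=\pr{P(s+1),E}$, and $\chi(E)=\pr{h,E}$.
\item $q_{t_1,\dots,t_j}:=(s-t_1)\cdots(s-t_j)$.
\end{itemize}
\end{NaC}

\section{Preliminaries}\label{sec:pre}
The threefold $X$ is simply connected, its Picard group is $\bZ H$, and $H^i(\mcO(k))=0$ for $i=1,2$ and all $k$ (see \cite{dol}). In particular $r$ and $c$ are integers.

\subsection{Tilt stability}
Let $\Coh^\beta(X)$ be the tilt of $\Coh(X)$ generated by the slope semistable sheaves of slope $>\beta$, including torsion sheaves, and the shifts $F[1]$ of those of slope $\le\beta$. For $\alpha>\beta^2/2$, tilt stability on it is defined by
\[
\nu_{\beta,\alpha}:=\frac{d-\alpha r}{c-\beta r}\in\bR\cup\{+\infty\}.
\]
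We give a semistable object of slope $-\cot(\pi\phi)$ the phase $\phi\in(0,1]$. We use the following standard facts from \cite{bmt} and \cite[Sections 3, 4 and Appendix B]{bms}; see also \cite[Section 2]{llpz}.
\begin{itemize}
\item Harder--Narasimhan (HN) filtrations define a slicing of $D^b(X)$. The largest and smallest phases $\phi^\pm(E)$ of any nonzero object are continuous in $(\beta,\alpha)$.
\item Semistable objects satisfy $c^2\ge2rd$. An object of $\Coh^\beta(X)$ with $c-\beta r=d-\alpha r=0$ is a zero-dimensional sheaf. Line bundles, suitably shifted, are always stable.
\item For objects of finite slope, Jordan--H\"older filtrations exist and stability is open in $(\beta,\alpha)$. A (semi)stable object of slope $\nu$ stays so along the line of slope $\nu$ through $(\beta,\alpha)$, inside the region $\alpha>\beta^2/2$.
\end{itemize}

\subsection{Chords}
For $a<b$, the \emph{chord} $I=(a,b)$ is the open segment from $(a,a^2/2)$ to $(b,b^2/2)$. At each of its points,
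\begin{equation}\label{eq:nu}
\pr{q_I,E}=2(d-\alpha r)-(a+b)(c-\beta r).
\end{equation}
Let $\phi_I\in(0,1)$ be the phase of the slope $(a+b)/2$, and choose a point of $I$. We write $E>I$ or $E\ge I$ if $\phi^-(E)>\phi_I$ or $\phi^-(E)\ge\phi_I$ there. We define $E<I$ and $E\le I$ in the same way using $\phi^+$. The zero object satisfies all four relations.

We say that $E$ \emph{lies on} $I$ if $I\le E\le I$. For example, $\mcO(k)$ lies on every chord $(a,k)$, and $\mcO(k)[1]$ lies on every chord $(k,b)$. Tensoring with $\mcO(1)$ replaces $I$ by $I+1$.

The pairs $(>I,\le I)$ and $(\ge I,<I)$ are t-structures. So each class is closed under extensions and is the orthogonal of its partner. To \emph{truncate $E$ at $I$} means, unless we say otherwise, to take the triangle $E'\to E\to E''$ with $E'>I$ and $E''\le I$.

\begin{lem}\label{lem:chord}
Let $I=(a,b)$ and $I'=(a',b')$ be chords.
\begin{enumerate}
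\item The four relations do not depend on the chosen point of $I$. For fixed $E$, the strict ones are open conditions on $I$, and the other two are closed.
\item If $a\le a'$ and $b\le b'$, then $E>I'$ implies $E>I$, and $E<I$ implies $E<I'$. The same holds for $\ge$ and $\le$. If $a<a'$ and $b<b'$, then $E\ge I'$ implies $E>I$, and $E\le I$ implies $E<I'$.
\item If $a'<b$, then $E\ge I$ implies $E[1]>I'$, and $E\le I'$ implies $E[-1]<I$. If $a'=b$, the same holds with non-strict conclusions.
\item If $E\ge I$ and $E[-1]\le I$, then $\pr{q_I,E}\ge0$. In particular, if $I\le E\le I'$ and $a'\le b$, then $\pr{q_I,E}\ge0\ge\pr{q_{I'},E}$.
\item If $E>I$, $E[-1]\le I$ and $r=c=d=0$, then $E$ is a zero-dimensional sheaf.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The subsets of $I$ where $\phi^-(E)>\phi_I$ and where $\phi^-(E)<\phi_I$ are open. So is the subset where equality holds: the last HN factor stays semistable along $I$, and the other factors keep phases $>\phi_I$ nearby. Since $I$ is connected, one of the three subsets is all of $I$. The same applies to $\phi^+$. Openness in $I$ follows from continuity, and closedness follows by taking orthogonals.

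(2) If $a<a'<b<b'$, the chords cross and $\phi_I<\phi_{I'}$, so the last assertion is clear at the crossing point. In general we join $I$ to $I'$ by a chain of such pairs. The other assertions follow by (1).

(3) For $a'<b$, choose $J=(a'',b'')$ with $\max\{a,a'\}<a''<b$ and $b''>\max\{b,b'\}$. Since $J$ crosses $I$, the relation $E\ge I$ gives $E[1]>J$, hence $E[1]>I'$. The rest follows by orthogonality and closedness.

Finally, (4) follows from \eqref{eq:nu} and (3). In (5), the phases of $E$ lie in $(\phi_I,\phi_I+1]$, so every HN factor has $c-\beta r=d-\alpha r=0$.
\end{proof}

In a truncation triangle, $E'$ is an extension of $E$ by $E''[-1]$, and $E''$ is an extension of $E'[1]$ by $E$. Together with (2) and (3), this lets $E'$ inherit upper bounds on $E$, and $E''$ inherit lower bounds. We will use this repeatedly.

\begin{lem}\label{lem:flat}
Let $E\neq0$ lie on $(a,b)$. Then
\[
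(r,c,d)=x(1,b,b^2/2)-y(1,a,a^2/2)\quad\text{with }x,y\ge0.
\]
If $x=0$, then $a\in\bZ$ and $E\cong\mcO(a)^{\oplus y}[1]$. If $y=0$, then $b\in\bZ$ and $E$ is a subsheaf of finite colength in $\mcO(b)^{\oplus x}$.
\end{lem}
\begin{proof}
The expression exists because $\pr{q_{a,b},E}=0$. We have $E\in\Coh^\beta(X)$ for all $\beta\in(a,b)$. Hence $c-ar=x(b-a)$ and $c-br=y(b-a)$ are non-negative. Also, the HN slopes of $\mcH^{-1}(E)$ are at most $a$, and those of $\mcH^0(E)$ are at least $b$.

A stable reflexive sheaf with $c^2=2rd$ is a projectively flat bundle \cite{bs}, hence a line bundle on our $X$. So a semistable sheaf with $c^2=2rd$ is, outside a finite set $Z$, an iterated extension of some $\mcO(k)$. Since $H^1(X\setminus Z,\mcO)=0$, it has finite colength in $\mcO(k)^{\oplus r}$.

If $y=0$, then $\mcH^{-1}(E)=0$ and $E$ is a torsion free semistable sheaf of slope $b$, so the previous paragraph applies. If $x=0$, then $\mcH^{-1}(E)$ is semistable of slope $a$ and $\dim\mcH^0(E)\le1$. The classical BG inequality forces $\mcH^0(E)$ to have finite length and $\mcH^{-1}(E)$ to satisfy $c^2=2rd$. Since $\Hom(\mcO_p,E)=0$ for all points $p$, we get $\mcH^{-1}(E)=\mcO(a)^{\oplus y}$. Since $\Ext^2(\mcO_p,\mcO)=0$, the sheaf $\mcH^0(E)$ is a summand of $E$, and so vanishes.
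\end{proof}

\section{The Gepner autoequivalence}\label{sec:G}
Let $T$ be the spherical twist at $\mcO$ \cite{st}. Thus $TE$ is the cone of $R\Gamma(E)\otimes\mcO\to E$, and $T\mcO=\mcO[-2]$. Put $GE:=T(E(1))$. The main theorem of \cite{ck} states that
\[
G^w\cong[2].
\]
We have $\pr{P,T^{\pm1}E}=\pr{P\mp P(0)h,E}$. Hence $G$ acts on polynomials by $P\mapsto(P-P(0)h)(s+1)$. Iterating this on $q_{0,1}$ shows that its characteristic polynomial is $z^4+(m-2)z^2+1$. Therefore
\begin{equation}\label{eq:sum}
v(E)+v(G^2E)+\dots+v(G^{w-2}E)=0.
\end{equation}
We call a chord $(a,b)$ \emph{inner} if $-1<a<b<0$. For an inner chord $I$ we have $\mcO>I$ and $\mcO[1]\le I+1$.

\begin{lem}\label{lem:G}
Let $I,J$ be inner chords. If $E>I$, then $GE>J$. Equivalently, if $E\le J$, then $G^{-1}E\le I$.
\end{lem}
\begin{proof}
Let $E>I$. Then $E(1)>I+1$, so $H^i(E(1))=\Hom(E(1),\mcO[3-i])^*$ vanishes for $i\ge2$. Hence $GE$ is built by extensions from $E(1)$ and objects $\mcO[j]$ with $j\ge0$. All of these are $>J$.
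\end{proof}

\begin{prop}\label{prop:G2}
Let $I$ be an inner chord. If $E\le I$, then $G^2E[-1]\le I$. Equivalently, if $E>I$, then $G^{-2}E[1]>I$.
\end{prop}
\begin{proof}
Let $E\le I=(a,b)$, and let $N\to G^2E[-1]\to N'$ be the truncation at $I$. We must show that $N=0$. The object $G^{w-2}N[-1]\cong G^{-2}N[1]$ is an extension of $E$ by $G^{-2}N'$, so it is $\le I$. By Lemma \ref{lem:G},
\[
G^jN>I,\qquad G^jN[-1]\le I\qquad(0\le j\le w-2).
\]
Thus $\pr{q_I,G^jN}\ge0$ in this range, and \eqref{eq:sum} gives $\pr{q_I,N}=\pr{q_I,G^2N}=0$.

Since $0<2<w-2$, the two displayed relations for $j=2$ hold for every inner chord $J$ in place of $I$. So the function $J\mapsto\pr{q_J,G^2N}$ has a minimum at $I$. Its partial derivatives there are $br-c$ and $ar-c$. Hence $G^2N$ has $r=c=d=0$, and it is a sheaf of finite length $l$ by Lemma \ref{lem:chord} (5).

For a point $p$, the class of $G^{-2}\mcO_p$ is $[\mcO_p]+[\mcO(-2)]-3[\mcO(-1)]$. Therefore
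\[
0=\pr{q_I,N}=l\,\bigl(1-a(1+b)-b(1+a)\bigr).
\]
The second factor is positive, so $l=0$.
\end{proof}

We draw two numerical consequences. Put
\[
R_1:=h(s+1)-(s+2)^2,\qquad R_2:=h(s)+(s-1)^2.
\]

\begin{cor}\label{cor:inner}
If $I<E\le J$ for some inner chords $I,J$, then $\pr{R_1,E}\le0$ and $\pr{R_2,E}\le0$.
\end{cor}
\begin{proof}
For every inner chord $K$ we have $GE>K$ and $G^{-1}E\le K$. Proposition \ref{prop:G2} then gives $G^{-1}E[1]>K$ and $GE[-1]\le K$. Thus $\pr{q_K,GE}\ge0\ge\pr{q_K,G^{-1}E}$. Let $q_K\to(s+1)^2$ in the first inequality and $q_K\to s^2$ in the second.
\end{proof}

We call $E$ \emph{central} if there are inner chords $I$ arbitrarily close to $(-1,0)$ with $I<E\le I+1$. If $(-1,0)<E<(0,1)$, then $E$ is central by openness. In that case we also have $H^i(E)=0$ for $i\notin\{0,1,2\}$, by Serre duality and the relations $\mcO\le(-1,0)$ and $\mcO[1]\ge(0,1)$.

\begin{prop}\label{prop:central}
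Let $E$ be central.
\begin{enumerate}
\item We have $\chi(E)\le3c$.
\item If $H^i(E)=0$ for $i<0$, then $h^0(E)-r\le d+\frac32c$.
\item If $H^i(E)=0$ for $i>2$, then $\pr{q_{1,2},E}\le0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $I<E\le I+1$ with $I$ inner. For $j\in\{0,1\}$, let $Y=Y_j$ be the cone of
\[
\bigoplus_{i\le j}H^i(E)\otimes\mcO[-i]\to E.
\]
Then $Y>I$. By the octahedral axiom, $Y$ is an extension of $TE$ by the remaining summands of $R\Gamma(E)\otimes\mcO$. So there is a triangle
\begin{equation}\label{eq:Y}
\bigoplus_{i>j}H^i(E)\otimes\mcO[2-i]\to T^{-1}Y\to E.
\end{equation}
It shows that $T^{-1}Y\le I+1$, that is, $G^{-1}Y\le I$. By Lemma \ref{lem:G} and Proposition \ref{prop:G2},
\[
GY>I,\quad GY[-1]\le I,\quad G^{-2}Y[1]>I,\quad G^{-2}Y\le I.
\]
Hence $\pr{q_I,GY}\ge0\ge\pr{q_I,G^{-2}Y}$. Letting $I\to(-1,0)$, we obtain $\pr{q_{-2,-1},Y}\ge0\ge\pr{q_{1,2},T^{-1}Y}$, that is,
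\[
2d+3c+2r(Y)\ge0\ge2d-3c+2\bigl(r(Y)+\chi(E)\bigr).
\]
Comparing the two sides gives (1). For (2), use $r(Y_0)=r-h^0(E)$. For (3), use $r(Y_1)+\chi(E)=r+h^2(E)$.
\end{proof}

\section{BG type inequality conjecture}\label{sec:bmt}
We first prove a linear form of the conjecture.

\begin{thm}\label{thm:linear}
Let $t_1<t_2<t_3$ be real numbers. If $(t_1,t_2)\le E\le(t_2,t_3)$, then $\pr{q_{t_1,t_2,t_3},E}\le0$.
\end{thm}
\begin{proof}
\emph{Step 1.} We begin with two cases:
\[
\text{(I)}\quad -1\le t_1<t_3\le0,\qquad\qquad\text{(II)}\quad -1<t_1<t_2=0<t_3<1.
\]
By truncations and Jordan--H\"older filtrations, we may assume either that $(t_1,t_2)<E<(t_2,t_3)$, or that $E$ is stable and lies on one of the two chords, say $(a,b)$.

In the second situation, take $x,y$ as in Lemma \ref{lem:flat}. If $xy=0$, that lemma gives the inequality. Otherwise $E$ also lies on every nearby chord $J$ with $\pr{q_J,E}=0$, by openness of stability. To first order this equation reads $y\,\delta a+x\,\delta b=0$. So we can move both end points inwards, which we do in case (I), or both outwards, which we do in case (II).

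Thus, by Lemma \ref{lem:chord} (1) and (2), we may assume that Corollary \ref{cor:inner} applies to $E$ in case (I), and that $E$ is central in case (II).

We claim that there is a cubic $R$ with leading coefficient $\kappa>0$ such that
\[
\pr{R,E}\le0,\qquad R(t_1)\le0=R(t_2)\le R(t_3).
\]
In case (II), take $R=h-3s=\frac m6s^3+(1-\frac m6)s$ and use Proposition \ref{prop:central} (1). In case (I), put $u=s+1$ and $u'=-s$, so that
\[
-R_1=uu'\Bigl(\frac m6(1+u)+\frac{u'}u\Bigr),\qquad
R_2=uu'\Bigl(\frac m6(1+u')+\frac u{u'}\Bigr).
\]
On $-1<s<0$ both brackets are positive. Their derivatives are $\frac m6-u^{-2}<0$ and $u'^{-2}-\frac m6>0$. So $R_1/R_2$ is increasing, and $R=R_2(t_2)R_1-R_1(t_2)R_2$ has the required properties.

Now Lagrange interpolation gives
\[
R=\kappa\,q_{t_1,t_2,t_3}+\frac{R(t_1)}{q_{t_2,t_3}(t_1)}\,q_{t_2,t_3}+\frac{R(t_3)}{q_{t_1,t_2}(t_3)}\,q_{t_1,t_2}.
\]
The last two terms are non-negative on $E$ by Lemma \ref{lem:chord} (4). This settles both cases.

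\emph{Step 2.} Let $t_1<t_2<t_3<t_4$, and assume the theorem for $(t_1,t_2,t_3)$ and $(t_2,t_3,t_4)$. We deduce it for $(t_1,t_i,t_4)$, where $\{i,j\}=\{2,3\}$. Let $(t_1,t_i)\le E\le(t_i,t_4)$, and truncate $E$ at $(t_2,t_3)$. Then
\[
(t_2,t_3)\le E'\le(t_i,t_4),\qquad(t_1,t_i)\le E''\le(t_2,t_3).
\]
We have
\[
q_{t_1,t_i,t_4}=q_{t_2,t_3,t_4}+(t_j-t_1)q_{t_i,t_4}=q_{t_1,t_2,t_3}-(t_4-t_j)q_{t_1,t_i}.
\]
By the assumption and Lemma \ref{lem:chord} (4), the middle expression is non-positive on $E'$, and the last one is non-positive on $E''$.

\emph{Step 3.} Put $\Sigma=\frac12\bZ\cup\{t_1,t_2,t_3\}$. Up to an integral translation, three consecutive points of $\Sigma$ are as in (I) or (II). By Step 2 and induction on the number of points of $\Sigma$ between the first and last entries, the theorem holds for every triple in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bmt}]
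If $c=\beta r$, the claim follows from $\overline\Delta_H(E)\ge0$. Otherwise $E$ lies on a chord $(a,b)$ through $(\beta,\alpha)$, and we can write
\[
v(E)=x(1,b,\tfrac{b^2}2,\tfrac{b^3}6)-y(1,a,\tfrac{a^2}2,\tfrac{a^3}6)+(0,0,0,z).
\]
Theorem \ref{thm:linear} for $(a,b,b+1)$ gives $z\le0$. Using $2\alpha-\beta^2=(\beta-a)(b-\beta)$, we compute $Q_{\alpha,\beta}(E)=-6m^2(c-\beta r)z\ge0$.
\end{proof}

\section{Construction of Bridgeland stability conditions}\label{sec:stab}
For a chord $I$, let $\mcA_I$ consist of the objects with $E>I$ and $E[-1]\le I$. For $I=(\beta-\alpha,\beta+\alpha)$ this is the double-tilted heart $\mcA^{\beta,\alpha}$ of \cite{bmt}. By \cite[Theorem 8.2, Proposition 8.10]{bms}, Theorem \ref{thm:bmt} implies the following.

\begin{thm}\label{thm:stab}
The hearts $\mcA^{\beta,\alpha}$ and the central charges
\[
-\ch_3^\beta+bH\ch_2^\beta+aH^2\ch_1^\beta+i\bigl(H\ch_2^\beta-\tfrac12\alpha^2H^3\ch_0\bigr)
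\]
form a continuous family of Bridgeland stability conditions on $X$, parametrized by all real $(\alpha,\beta,a,b)$ with $\alpha>0$ and $a>\frac16\alpha^2+\frac12|b|\alpha$.
\end{thm}

Line bundles are stable throughout this family (see \cite[Section 7]{li25}). We use the family to refine Proposition \ref{prop:central} (3).

Let $\tau=(t_1,t_2,t_3)$. A chord $I=(a,b)$ \emph{interlaces} $\tau$ if $t_1<a<t_2<b<t_3$. After a linear change of the central charge which preserves the heart, Theorem \ref{thm:stab} says that
\[
\sigma_{\tau,I}:=\bigl(-\pr{q_\tau,-}+i\pr{q_I,-},\ \mcA_I\bigr)
\]
is a stability condition whenever $I$ interlaces $\tau$. We write $E>\tau$ if all phases of $E$ for $\sigma_{\tau,I}$ are $>\frac12$, and $E\le\tau$ if they are all $\le\frac12$. By definition,
\begin{equation}\label{eq:tauI}
E>\tau\ \Rightarrow\ E>I,\qquad E\le I\ \Rightarrow\ E\le\tau\ \Rightarrow\ E[-1]\le I.
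\end{equation}
Moreover, $\pr{q_\tau,E}\ge0$ if $E>\tau$ and $E[-1]\le\tau$, and such an $E$ is zero if $v(E)=0$.

\begin{lem}[cf.\ \cite{li25}]\label{lem:triple}
The following statements hold.
\begin{enumerate}
\item These relations do not depend on $I$, and $E>\tau$ is open in $\tau$.
\item If $t_i<t_i'$ for all $i$, then $E>\tau'$ implies $E>\tau$.
\item If $t_3<0$, then $\mcO>\tau$. If $t_1<0<t_2$, then $\mcO[1]\le\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) It is enough to compare chords $I,J$ for which the slicings are at distance $<\frac12$. Let $E>\tau$ with respect to $I$, and let $E''$ be its part of phase $\le\frac12$ with respect to $J$. Then the phases of $E''$ lie in $(\frac12,1)$ for $I$, and in $(0,\frac12]$ for $J$. The two central charges have the same real part, so $E''=0$. Openness follows from continuity.

(2) We may assume $t_1<t_1'<t_2<t_2'<t_3<t_3'$. Then $q_\tau-q_{\tau'}$ is a positive multiple of $q_I$ for a chord $I$ interlacing both triples. So $\sigma_{\tau,I}$ and $\sigma_{\tau',I}$ have the same semistable objects, and $\pr{q_\tau,-}\ge\pr{q_{\tau'},-}$ on $\mcA_I$.

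(3) In the first case $\mcO\in\mcA_I$ and $q_\tau(0)>0$. In the second, choose $I$ with $a<0<b$. Then $\mcO[1]\in\mcA_I$, and again $q_\tau(0)>0$. The claims follow since $\mcO$ is stable.
\end{proof}

\begin{prop}\label{prop:cubic}
Let $t\le-2$. If $(-1,0)<E<(0,1)$ and $E>(t,-1,0)$, then $\pr{q_{t+2,1,2},E}\le0$.
\end{prop}
\begin{proof}
Consider triples $\tau,\tau'$ close to $(t,-1,0)$ whose last two entries form inner chords. By Lemma \ref{lem:triple}, the proof of Lemma \ref{lem:G} shows that $F>\tau$ implies $GF>\tau'$.

The proof of Proposition \ref{prop:G2} also applies, with a shorter ending. The function $\tau'\mapsto\pr{q_{\tau'},G^2N}$ has minimum $0$ at $\tau$. Since $q_\tau$ and its three partial derivatives span all polynomials of degree $\le3$, we get $v(G^2N)=0$, so $N=0$. Thus $F>\tau$ implies $G^{-2}F[1]>\tau$.

We have $E>\tau$ by openness. We also have $E\le\tau+1$ by \eqref{eq:tauI}, since $\tau+1$ is interlaced by a chord close to $(0,1)$. Let $Y=Y_1$ be as in the proof of Proposition \ref{prop:central}. As there, $Y>\tau$ and $G^{-1}Y\le\tau$, and hence $\pr{q_\tau,G^{-2}Y}\le0$. Letting $\tau\to(t,-1,0)$ and using \eqref{eq:Y}, we obtain
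\[
0\ge\pr{q_{t+2,1,2},T^{-1}Y}=\pr{q_{t+2,1,2},E}-2(t+2)h^2(E)\ge\pr{q_{t+2,1,2},E}.\qedhere
\]
\end{proof}

\section{Clifford type theorem}\label{sec:cliff}
For integers $1\le j<k$, and for $k\ge1$ respectively, define
\begin{align*}
P_{j,k}&:=\frac m6\Bigl(s-\frac6{mjk}\Bigr)(s-j)(s-k),\\
\Lambda_k&:=h(s-k)-3(s-k)+\frac{h_k-3k-1}{(k+1)(k+2)}\,q_{k+1,k+2}.
\end{align*}
The coefficient of $q_{k+1,k+2}$ is zero for $k=1$ and positive for $k\ge2$. Both cubics have leading coefficient $m/6$ and constant term $-1$. So there are affine functions $g_k,f_k$ with
\[
P_{k,k+1}=h-1-s\,g_k(s),\qquad\Lambda_k=h-1-s\,f_k(s).
\]
For an object $F$ with $c>0$, the inequality $\pr{P_{k,k+1},F}\le0$ means $\chi(F)-r\le c\,g_k(2d/c)$, and similarly for $\Lambda_k$ and $f_k$. We have
\[
g_k(k)=1/a_k,\quad g_k(k+1)=1/a_{k+1},\quad f_k(k+1)=1/b_{k+1},\quad f_1(1)=1/a_1.
\]
For $k\ge2$, the numbers $\Lambda_k(k)$ and $P_{k+1,k+2}(k)$ are positive, and
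\[
P_{k-1,k}(k+1)=\frac m3(k+1)-\frac2{k(k-1)}\ge1=\Lambda_k(k+1).
\]
Therefore, for $k\ge2$,
\begin{equation}\label{eq:cross}
\begin{gathered}
\max\{f_k(k),\,g_{k+1}(k)\}<g_{k-1}(k),\\
g_{k-1}(k+1)\le f_k(k+1)<g_{k+1}(k+1).
\end{gathered}
\end{equation}
In particular all $g_k$ and $f_k$ have positive slope. Define
\[
\gamma(n):=\begin{cases}
\max\{1,(n+3)/2\} & (n<1)\\
f_1(n) & (1\le n<2)\\
\max\{g_{k-1}(n),\min\{g_{k+1}(n),f_k(n)\}\} & (k\le n<k+1,\ k\ge2).
\end{cases}
\]
This function is non-decreasing, and strictly increasing for $n\ge-1$. It is continuous except at the integers $k\ge1$, where it jumps from $1/b_k$ to $1/a_k$.

Following \cite{li19}, we call $E\in\Coh^0(X)$ \emph{Brill--Noether (BN) semistable} if it is $\nu_{0,\alpha}$-semistable for all small $\alpha>0$. The aim of this section is the following bound.

\begin{prop}\label{prop:cliff}
Let $E$ be BN semistable with $c>0$ and $n:=2d/c>-1$. Then $h^0(E)\le r+c\,\gamma(n)$.
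\end{prop}

We need two lemmas.

\begin{lem}\label{lem:P}
Let $1\le j<k$ be integers. If $F>(0,1)$ and $(0,j)\le F\le(j,k)$, then $\pr{P_{j,k},F}\le0$.
\end{lem}
\begin{proof}
We use induction on $k$. For $k=2$, take the triangle $F'\to F\to F''$ with $F'\ge(1,2)$ and $F''<(1,2)$. Then $F'$ lies on $(1,2)$, so $\pr{P_{1,2},F'}=\frac m6\pr{q_{1,2,3},F'}\le0$ by Theorem \ref{thm:linear}. Also $(0,1)<F''<(1,2)$, so $\pr{\Lambda_1,F''}\le0$ by Proposition \ref{prop:central} (1), and $\pr{q_{0,1},F''}\ge0$. We conclude by the identity $P_{1,2}=\Lambda_1-\frac12q_{0,1}$.

For $k\ge3$, put $i=\max\{j,2\}<k$ and truncate $F$ at $(1,i)$. Write $\{1,i\}=\{j,j'\}$. Then
\[
P_{j,k}=\frac m6\Bigl(q_{1,i,k}+\Bigl(j'-\frac6{mjk}\Bigr)q_{j,k}\Bigr)=P_{1,i}-\frac{P_{1,i}(k)}{k(k-j)}\,q_{0,j},
\]
where $j'>6/(mjk)$ and $P_{1,i}(k)>0$. Since $(1,i)\le F'\le(j,k)$, the middle expression is non-positive on $F'$, by Theorem \ref{thm:linear} and Lemma \ref{lem:chord} (4). Since $F''>(0,1)$ and $(0,j)\le F''\le(1,i)$, the last expression is non-positive on $F''$, by induction and the same lemma.
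\end{proof}

\begin{lem}\label{lem:modify}
Let $E$ lie on $(0,n)$, with $c>0$ and $H^i(E)=0$ for $i\notin\{0,1,2\}$. Then there is an object $F$ on $(0,n)$, with the same $c$ and $d$, such that
\[
\chi(F)-r(F)=h^0(E)-r(E),\qquad F>(0,b)\ \text{ for all }0<b<n.
\]
\end{lem}
\begin{proof}
We work at a point of the chord. The object $\mcO[1]$ is stable of the same slope as $E$, and it has no zero-dimensional quotient. So any nonzero map $E\to\mcO[1]$ is surjective, and its kernel lies on the chord.

By Serre duality, $\Hom(E,\mcO[1])$ has dimension $h^2(E)$ and $\Ext^1(E,\mcO[1])$ has dimension $h^1(E)$. Since $H^1(\mcO)=H^2(\mcO)=0$, passing to the kernel lowers the first dimension by one and preserves the second. Do this $h^2(E)$ times, and let $F$ be the universal extension of the result by $\mcO[1]^{\oplus h^1(E)}$. Then $F$ lies on $(0,n)$, we have $\Hom(F,\mcO[1])=0$, and $[F]=[E]+(h^2(E)-h^1(E))[\mcO]$. This gives the equality.

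Truncate $F$ at $(0,b)$. Then $(0,n)\le F''\le(0,b)$, so $F''$ lies on both chords and has $c=d=0$. By Lemma \ref{lem:flat}, it is a sum of copies of $\mcO[1]$. Hence the map $F\to F''$ is zero, which forces $F''=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cliff}]
The object $\mcO[1]\in\Coh^0(X)$ has infinite slope. With Serre duality, this gives $H^i(E)=0$ for $i\notin\{0,1,2\}$. For small $\alpha$, the object $E$ lies on a chord $(a,b)$ with $ab=-2\alpha$, and $a+b\to n$ as $\alpha\to0$.

(0) Assume $|n|<1$. Then $-1<a<0<b<1$ for small $\alpha$. So $E$ is central, and Proposition \ref{prop:central} (2) applies.

In the remaining cases, $E$ lies on $(0,n)$ by closedness. Take $F$ as in Lemma \ref{lem:modify}. We must show that $\chi(F)-r(F)\le c\,\gamma(n)$.

(1) Assume $1\le n<2$. We have $F>(0,b)$ for all $b\in(0,1)$, and $F<(1,2)$. So $F(-1)$ is central by openness, and $\pr{\Lambda_1,F}\le0$ by Proposition \ref{prop:central} (1).

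(2) Assume $k\le n<k+1$ with $k\ge2$. Put $P=P_{k-1,k}$, and let $P'$ be either $\Lambda_k$ or $P_{k+1,k+2}$. By the definition of $\gamma$, it is enough to prove for each choice that
\begin{equation}\label{eq:or}
\pr{P,F}\le0\quad\text{or}\quad\pr{P',F}\le0.
\end{equation}
By \eqref{eq:cross}, we have $P'=P-\kappa\,q_{0,x}$ for some $\kappa>0$ and $x\in(k,k+1]$.

Consider any triangle $F'\to F\to F''$ with
\begin{equation}\label{eq:cut}
F'>(k-1,k),\qquad F''[-1]\le(0,k).
\end{equation}
By Lemma \ref{lem:chord} (3), $F'[1]>(0,b)$ for all $b>0$. Hence $F'\le(0,n)\le F''$. In particular
\[
(k-1,k)<F'<(k,k+1),\qquad F''>(0,1).
\]
By Lemma \ref{lem:chord} (4), we have $\pr{q_{0,x},F'}\le0$ if $n\le x$, and $\pr{q_{0,x},F''}\ge0$ if $n\ge x$. Suppose now that
\begin{equation}\label{eq:two}
\pr{P',F'}\le0,\qquad\pr{P,F''}\le0.
\end{equation}
If $n\le x$, then also $\pr{P,F'}\le0$. If $n\ge x$, then also $\pr{P',F''}\le0$. In both cases \eqref{eq:or} follows. It remains to find a triangle satisfying \eqref{eq:cut} and \eqref{eq:two}.

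For $P'=\Lambda_k$, truncate $F$ at $(k-1,k)$. Then \eqref{eq:cut} holds. The first inequality in \eqref{eq:two} follows from Proposition \ref{prop:central} (1) and (3) for $F'(-k)$. The second is Lemma \ref{lem:P}.

For $P'=P_{k+1,k+2}$, put $\tau=(0,k-1,k)$ and take the triangle with $F'>\tau$ and $F''\le\tau$. By openness, $F'>\tau+\epsilon$ for small $\epsilon>0$, and $(k-1,k)$ interlaces $\tau+\epsilon$. The chord $(0,k)$ is a limit of chords interlacing $\tau$. So \eqref{eq:cut} follows from \eqref{eq:tauI}. Proposition \ref{prop:cubic} for $F'(-k)$ and $t=-k$ gives $\pr{q_{2,k+1,k+2},F'}\le0$. The difference $\frac6mP'-q_{2,k+1,k+2}$ is a positive multiple of $q_{k+1,k+2}$, which is non-positive on $F'$. Hence $\pr{P',F'}\le0$.

Finally, let $N\to F''\to N'$ be the truncation at $(k-1,k)$. Lemma \ref{lem:P} gives $\pr{P,N'}\le0$. For every chord $I$ interlacing $\tau$ we have $N>I$ and $N'[-1]\le I$, so the phases of $N$ for $\sigma_{\tau,I}$ lie in $(0,\frac12]$. Letting $I\to(k-1,k)$, we get $\pr{q_\tau,N}\le0\le\pr{q_{k-1,k},N}$. The difference $q_\tau-\frac6mP$ is a positive multiple of $q_{k-1,k}$. Hence $\pr{P,N}\le0$, and \eqref{eq:two} holds.
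\end{proof}

\section{Stronger BG inequality}\label{sec:main}
\begin{prop}\label{prop:tilt}
Let $\alpha>0$, and let $E\in\Coh^0(X)$ be $\nu_{0,\alpha}$-semistable with $c>0$. Then $-r/c\le\gamma(2d/c)$.
\end{prop}
\begin{proof}
We use induction on the integer $c$. Suppose first that $E$ is BN semistable. If $2d/c>-1$, apply Proposition \ref{prop:cliff}. If $2d/c\le-1$, then $c^2\ge2rd$ gives $-r/c\le1$.

Otherwise $E$ is strictly $\nu_{0,\alpha_0}$-semistable for some $\alpha_0\in(0,\alpha]$. Its Jordan--H\"older factors have $0<c_i<c$, and one of them has $-r_i/c_i\ge-r/c$. Equality of the slopes then gives $d_i/c_i\le d/c$. By induction,
\[
-r/c\le-r_i/c_i\le\gamma(2d_i/c_i)\le\gamma(2d/c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For integral slopes, \eqref{eq:main} is the classical inequality. Passing to Jordan--H\"older factors and double duals, we may assume that $E$ is stable and reflexive. Using $E\mapsto E^\vee$ and $E\mapsto E^\vee(-1)$, we may also assume that $\mu(E)=-x$ with $0<x\le\frac12$.

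The object $E[1]$ is $\nu_{0,\alpha}$-stable for $\alpha\gg0$. Indeed, let $S$ be a nonzero proper subobject. Reflexivity gives $c(S)>0$, and stability applied to $\mcH^{-1}(S)\subset E$ gives $-r(S)/c(S)<1/x$. The difference is at least $c(E)^{-2}$, since $c(S)\le|c(E)|$. Now $\nu_{0,\alpha}(S)=\nu_{0,1}(S)-(\alpha-1)r(S)/c(S)$, and $\nu_{0,1}(S)$ is bounded above independently of $S$.

Proposition \ref{prop:tilt} therefore gives
\begin{equation}\label{eq:gamma}
1/x\le\gamma(-2\xi(E)/x).
\end{equation}
Consider the change of coordinates $(n,g)\mapsto(x,\xi)=(1/g,-n/(2g))$ for $g>0$. For $u'>0$, it turns $g\le u+u'n$ into $\xi\le(ux-1)/(2u')$. It sends the graph of $g_k$ to that of $\ell_k$. It sends the graph of $f_k$ to that of $\lambda_k$, because $\Lambda_k(k+1)=1$ and $3\Lambda_k(k)-\Lambda_k(k-1)=1$. It sends the vertical segment which fills the jump of $\gamma$ at $k$ to the segment $B_kA_k$.

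So the graph of $\gamma$ over $n\ge1$, with its jumps filled in, becomes the graph of $\Xi$ over $(0,\frac12]$. Since $\gamma$ is increasing, \eqref{eq:gamma} says that $\xi(E)\le\Xi(x)$.
\end{proof}

\section{Optimality}\label{sec:sharp}
For an $N$-dimensional vector space $V$, a \emph{Kronecker module} of dimension $(a,b)$ is a linear map $\bC^a\to\bC^b\otimes V$. It is \emph{stable} if every nonzero proper submodule, of dimension $(a',b')$, satisfies $ab'>a'b$. For $N\ge3$, stable modules exist for all coprime $a,b>0$ with $a^2+b^2-Nab\le1$ \cite{kac,dre}. This includes the cases $b/a=N$ and $\theta(N)^{-1}<b/a<\theta(N)$.

\begin{lem}\label{lem:kron}
Let $A,B$ be slope stable bundles with $\mu(A)<\mu(B)$, and let $\ell$ be the affine function with $\ell(\mu(A))=\xi(A)$ and $\ell(\mu(B))=\xi(B)$. Let $\varphi\colon A^{\oplus a}\to B^{\oplus b}$ be given by a stable Kronecker module for $V=\Hom(A,B)$. Suppose that the class $b[B]-a[A]$ has positive rank and slope $\mu_0$.

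Assume that every semistable sheaf with slope in $[\mu(A),\mu_0]$ satisfies $\xi\le\ell(\mu)$, with strict inequality if $\mu(A)<\mu<\mu(B)$. Then the cokernel of $\varphi$ has a stable quotient of rank $b\,r(B)-a\,r(A)$, with slope $\mu_0$ and $\xi=\ell(\mu_0)$.
\end{lem}
\begin{proof}
Let $E$ be the cokernel, let $Q$ be a stable torsion free quotient of minimal slope, and put $E'=\ker(E\to Q)$. The slopes of $\ker\varphi$ are at most $\mu(A)$, so $\mu(B)\le\mu(Q)\le\mu(E)\le\mu_0$. The HN slopes of $E'$ are at least $\mu(Q)$.

The sheaf $K=\ker(B^{\oplus b}\to Q)$ is an extension of $E'$ by the image of $\varphi$, so its HN slopes lie in $[\mu(A),\mu(B)]$. The additive function $r(\xi-\ell(\mu))$ vanishes on $B$. It is non-positive on $Q$ and on each HN factor of $K$, so it vanishes on all of them. Hence $\xi(Q)=\ell(\mu(Q))$, and there is an exact sequence
\[
0\to K_B\to K\to K_A\to0
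\]
in which $K_B,K_A$ are zero or semistable of slopes $\mu(B),\mu(A)$.

The cokernel of $A^{\oplus a}\to K_A$ is a quotient of $E'$ with $c=\mu(A)r$, so it is supported in codimension at least two. The kernel of this map and $K_B$ are saturated subsheaves of $A^{\oplus a}$ and $B^{\oplus b}$, zero or of the same slope. They are therefore of the form $A\otimes U$ and $B\otimes W$, and $(U,W)$ is a submodule.

Let $(a'',b'')$ be the dimension of the quotient module. Then $Q$ has the rank and slope of $b''[B]-a''[A]$, so $b''>0$. If $(U,W)\ne0$, stability gives $a''/b''>a/b$. Then $\mu(Q)>\mu_0$, which is impossible. Thus $(a'',b'')=(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By dualizing and twisting, it suffices to attain equality at one of the slopes $\pm x$. The definition of $\Xi$, the monotonicity of $\gamma$ and \eqref{eq:cross} give the following facts.
\begin{itemize}
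\item[(a)] $\Xi(x)\le-kx/2$ on $[0,b_k]$.
\item[(b)] For $k\ge2$, the graphs of $\ell_{k+1}$ and $\ell_{k-1}$ cross over a point $x_k\in(a_{k+1},a_k)$, strictly below the graph of $\ell_k$. We have $\Xi\le\ell_{k+1}$ on $[a_{k+1},x_k]$ and $\Xi\le\ell_{k-1}$ on $[x_k,a_k]$.
\item[(c)] $\Xi<\ell_k$ on $(a_{k+1},a_k)$ for all $k\ge1$. For $k\ge2$ this follows from (b). For $k=1$ it holds because $B_2$ lies strictly below the graph of $\ell_1$.
\end{itemize}
We apply Lemma \ref{lem:kron}, checking its assumption with Theorem \ref{thm:main} and these facts. In each case $\Xi(|\mu_0|)\le\ell(\mu_0)$, so the resulting sheaf attains equality in \eqref{eq:main}. Write $\rho=b/a$.

(1) Take $(A,B)=(\mcO(-k),\mcO)$, so that $N=h_k$ and $\mu_0=k/(\rho-1)$. For $\mu_0\le b_k$ the assumption holds by (a) and the classical inequality. The values $h_k-1\le\rho<\theta(h_k)$ give the stated interval, and $\rho=h_k$ gives $x=a_k$.

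For $\rho=h_k$ the cokernel is the dual of the bundle
\[
M_k:=\ker\bigl(H^0(\mcO(k))\otimes\mcO\to\mcO(k)\bigr).
\]
So $M_k$ is stable, as is known from \cite{jr}, and $(\mu,\xi)(M_k^\vee)=A_k$. Since $M_k[1]=T\mcO(k)$, we have $\dim\Hom(M_k,M_{k+1})=4$. Note also that $1<r(M_{k+1})/r(M_k)\le10/3<\theta(4)$.

(2) If $x\le x_k$, take $(A,B)=(M_{k+2}^\vee,M_{k+1}^\vee)$ and $\mu_0=x$. If $x\ge x_k$, take $(A,B)=(M_{k-1},M_k)$ and $\mu_0=-x$. The assumption holds by (b) and (c). The ratio $\rho$ giving this $\mu_0$ satisfies $\rho>r(A)/r(B)>\theta(4)^{-1}$. The condition $\rho<\theta(4)$ is $x>p_{k+1,k+2}$ in the first case and $x<p_{k,k-1}$ in the second. These two end points are irrational.

(3) Let $m=2$. Since $\Xi=\ell_1$ on $[\frac16,\frac29]$, the pair $(M_1,M_2)$ works for $\frac16\le x<p_{2,1}=\frac{3-\sqrt3}6$. Next take $(A,B)=(\mcO(-1),M_1)$, for which $N=6$ and $\ell(-x)=x-\frac12$. We have $\Xi(x)=x-\frac12$ on $[\frac14,\frac13]$. We also have $\Xi(x)<x-\frac12$ on $(\frac13,1)$, because $\Xi<0$ on $(0,\frac23)$. The slope is $-(\rho-1)/(3\rho-1)$, and the values $3\le\rho<\theta(6)$ give $\frac14\le x<1-\frac1{\sqrt2}$.

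It remains to prove the asymptotic formula. Let $x\in[a_k,a_{k-1}]$ with $k$ large. Then $k=\sqrt{6/(mx)}+O(1)$ and $-kx/2\le\Xi(x)\le-(k-1)x/2$. Hence
\[
\Phi(x)\le\Xi(x)=-\sqrt{3x/(2m)}+O(x).
\]
The interval $J_k\subset(a_{k+1},a_k)$ in (2) has length asymptotic to $(2-\sqrt3)(a_k-a_{k+1})$, which is of order $k^{-3}$. So $x-J_k$ is an interval of that length, consisting of positive numbers of size $O(k^{-3})$. In this range, consecutive numbers $a_j$ differ by $O(k^{-9/2})$. Thus $x=y+a_j$ for some rational $y\in J_k$ and some $a_j=O(x^{3/2})$.

Let $E$ be a stable sheaf of slope $y$ attaining equality. The sheaf $E\otimes M_j^\vee$ is semistable of slope $x$, since tensor products preserve semistability in characteristic zero. Therefore
\[
\Phi(x)\ge\Xi(y)+\Xi(a_j)+ya_j=-\sqrt{3x/(2m)}+O(x^{3/4}).\qedhere
\]
\end{proof}

\end{document}
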